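# The Schottky–Jung relations as equations for the moduli space of curves

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The purpose of this paper is to show that the relations of Schottky and Jung define the moduli space of curves, as a scheme, near every one of its points. The ground field is $\mathbb C$ and the genus $g$ is at least $3$.

The co-ordinates in which this happens are the square roots $\psi_m$ of the even theta-constants. Tsuyumine [T] showed that these exist on a finite cover of $M_g$, and Shepherd-Barron [SB] identified them locally with pure spinors. The theta-constants of a Jacobian are the $\psi_m^2$. By Schottky and Jung, those of the Prym variety attached to a point $\eta$ of order $2$ are the products $\psi_m\psi_{m+\eta}$, up to roots of unity and a common factor. Substituting both sets of expressions into Riemann's quartic relations gives equations of degree $8$, which define a projective scheme $\mathcal S$.

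The main result, Theorem 4.1, is that *a finite cover of $M_g$ is an open subscheme of $\mathcal S$, and is a connected component of the part of $\mathcal S$ that lies over indecomposable abelian varieties.* Thus no other component of $\mathcal S$ passes through any smooth curve, however special, and $\mathcal S$ is smooth there. Hyperelliptic curves are included. This is the counterpart for curves of Mumford's theorem [M1] that the moduli space of abelian varieties with a suitable level structure is open in the scheme cut out by Riemann's quartics.

The relations were found in [SJ] and proved by Farkas and Rauch [FR]. Once the radicals are eliminated, they define the *big* Schottky locus if one $\eta$ is used and the *small* one if all are used. It is conjectured that the small locus is the closure of the Jacobian locus; see [Gr]. This was proved for $g=4$ by Igusa [I2] and by Freitag, and the case $g=5$ is treated in a preprint of Siegel [Si].

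In arbitrary genus, van Geemen [vG] showed that the Jacobians form an irreducible component of the small locus, and Donagi [D1] did the same for the big one. Farkas, Grushevsky and Salvati Manni [FGS] obtained this conclusion from explicit equations, of degree $2^{3\cdot2^{g-4}+1}$. These proofs work by degeneration, and do not decide whether another component passes through a given Jacobian. For the big locus this does happen: in genus $5$ it contains the intermediate Jacobians of cubic threefolds [D2], and these specialize to hyperelliptic Jacobians [C].

Our method is to compute the tangent space at an arbitrary curve. Let $L$ be a double point of the theta divisor such that $L\otimes\eta$ is not effective. Then $L$ determines a second order theta function on the Prym variety that vanishes to order $4$ at the origin. By the heat equation, a deformation that preserves the relations for $\eta$ must then annihilate the tangent cone at $L$. Every double point is reached by some $\eta$, and by Green's theorem [G] the tangent cones span the quadrics through the canonical curve.

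The pairing of tangent cones with the heat equation is due to Andreotti and Mayer [AM]. Related links between second order theta functions and singularities of theta divisors appear in [vGI]. In Section 5 we also recover the theorems of van Geemen and Donagi, in the sharper form that the Jacobian component has multiplicity one.

The Schottky–Jung conjecture itself is not proved here. Components of $\mathcal S$ that contain no smooth curve are not excluded.

## 2. Theta functions and Riemann's quartics

This section fixes notation and collects facts that hold for every principally polarized abelian variety.

For $\tau$ in Siegel's space $\mathfrak H_g$, put $A=\mathbb C^g/(\mathbb Z^g+\tau\mathbb Z^g)$. A characteristic is a pair $m=[a,b]$ with $a,b\in\{0,1\}^g$, and characteristics are added modulo $2$. Put
$$\theta_m(z,\tau)=\sum_{k\in\mathbb Z^g+a/2}\exp\big(\pi i\,{}^tk\tau k+2\pi i\,{}^tk(z+b/2)\big).$$
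We write $\theta=\theta_0$, with divisor $\Theta$, and $\theta_m(\tau)=\theta_m(0,\tau)$. The functions
$$\sum_{k\equiv j\ (N)}\exp\big(\pi i\,{}^tk\tau k/N+2\pi i\,{}^tkz\big),\qquad j\in(\mathbb Z/N)^g,$$
form a basis of $H^0(A,N\Theta)$. They are denoted by $\vartheta_j$, $X_j$ and $Z_j$ when $N=2$, $4$ and $8$ respectively.

A tangent vector to $\mathfrak H_g$ is a symmetric matrix $\xi$, or intrinsically an element of $\operatorname{Sym}^2T_0A$. The heat equation reads
$$4\pi iN\,\partial_\xi f=\langle\xi,\operatorname{Hess}f\rangle:=\sum\xi_{ij}\,\partial^2f/\partial z_i\partial z_j$$
for each of the functions above, with $N=1$ for $\theta_m$. Throughout, $\epsilon^2=0$.

Multiplying the series gives, for even $m=[a,b]$,
$$\theta(x+y)\theta(x-y)=\sum_\sigma\vartheta_\sigma(x)\vartheta_\sigma(y),\tag{1}$$
$$\theta_m(x)^2=\sum_\sigma(-1)^{\sigma\cdot b}\vartheta_\sigma(x)\vartheta_{\sigma+a}(0).\tag{2}$$
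Put $\alpha(\tau)=(\vartheta_\sigma(0,\tau))_\sigma$ and $Q_m(u)=\sum_\sigma(-1)^{\sigma\cdot b}u_\sigma u_{\sigma+a}$. Then $\theta_m(\tau)^2=Q_m(\alpha(\tau))$. The $Q_m$ with $m$ even are a basis of the quadratic forms in $u$, so they define a Veronese embedding.

**Lemma 2.1.** *Suppose that $\mathcal L$ is algebraically equivalent to $k\Theta$, with $0<k<N^2$. Then no non-zero section of $\mathcal L$ vanishes on all of $A[N]$.*

*Proof.* (Compare [PS].) Let $M$ be a general translate of $\mathcal O(\Theta)$. The bundle $[N]^*M\otimes\mathcal L^{-1}$ is ample, so it has a non-zero section. It is therefore enough to treat $[N]^*M$ in place of $\mathcal L$.

Now $H^0([N]^*M)=\bigoplus H^0(M\otimes P)$, summed over the $N$-torsion line bundles $P$. Restriction to $A[N]$ is the direct sum of the maps that evaluate at $0$. Each summand is a line, and since $M$ is general its generator does not vanish at $0$. ∎

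The next lemma is well known.

**Lemma 2.2.** *If $(A,\Theta)$ is indecomposable and $\partial_\xi\alpha\in\mathbb C\alpha$, then $\xi=0$.*

*Proof.* Pair the relation with $(\vartheta_\sigma(x))_\sigma$ and use (1) and the heat equation. This shows that $\sum\xi_{ij}(\theta\,\partial_i\partial_j\theta-\partial_i\theta\,\partial_j\theta)$ is a multiple of $\theta^2$. So $\sum\xi_{ij}\,\partial_i\theta\,\partial_j\theta$ vanishes on $\Theta$. Since $\Theta$ is irreducible its Gauss map is dominant ([BL], 4.4.2), and so $\xi=0$. ∎

Let $\mathbb P_g$ be the projective space whose co-ordinates are indexed by the even characteristics. We have $\theta_{[a,b]}(\tau)=\sum_{j\equiv a\,(2)}i^{\,j\cdot b}X_j(0,\tau)$. This substitution identifies $\mathbb P_g$ with the projectivized space of vectors $(x_j)_{j\in(\mathbb Z/4)^g}$ such that $x_{-j}=x_j$.

For a character $\chi$ of $(\mathbb Z/2)^g$, and $s,d\in(\mathbb Z/8)^g$ that are congruent modulo $2$, put
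$$B_\chi(s,d)=\sum_{f\in(\mathbb Z/2)^g}\chi(f)\,x_{(s+d)/2+2f}\,x_{(s-d)/2+2f}.$$
These span the quadratic forms in the $4^g$ variables $x_j$. With $Z_{\chi,s}=\sum_f\chi(f)Z_{s+4f}$, multiplying the series gives
$$B_\chi(s,d)(X(z))=Z_{\chi,s}(z)\,Z_{\chi,d}(0).\tag{3}$$
So the theta-constants satisfy
$$B_\chi(s,d)B_\chi(s',d')=B_\chi(s,d')B_\chi(s',d),\qquad s\equiv d\equiv s'\equiv d'\pmod 2.\tag{4}$$
These are *Riemann's quartics*, in Mumford's form; they are compared with the classical form in [FS]. Let $\mathcal R_g\subset\mathbb P_g$ be the scheme that they define.

By Igusa ([I1], Chapter V), the theta-constants embed the smooth variety $A_g(4,8)$ in $\mathbb P_g$. The next result is Mumford's [M1] when the level is divisible by $8$; see also [K3]. We need it at level $4$, and so include a proof.

**Proposition 2.3.** *The map $A_g(4,8)\to\mathcal R_g$ is an open immersion.*

*Proof.* By Igusa's theorem it is enough to show that the tangent space to $\mathcal R_g$ at $q=X(0,\tau)$ has dimension at most $g(g+1)/2$.

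Embed $A$ by $W=H^0(A,4\Theta)$, with homogeneous ideal $I$. The section ring is Koszul [K2]. Hence $A$ is projectively normal and $I$ is generated by quadrics. Moreover, the syzygies on a basis of these quadrics are generated by linear syzygies and the trivial ones $G\cdot G'-G'\cdot G$ ([Ma], Proposition 2.8).

The $Z_{\chi,s}$ with $s\in\{0,\dots,3\}^g$ are a basis of $H^0(A,8\Theta)$. So, by (3) and projective normality, for each $\chi$ and each class modulo $2$ we can fix $d_0$ in that class with $Z_{\chi,d_0}(0)\ne0$. For a vector $p$ define quadrics in $x$ by
$$G^p_{\chi,s,d}(x)=B_\chi(s,d)(x)\,B_\chi(d_0,d_0)(p)-B_\chi(s,d_0)(x)\,B_\chi(d_0,d)(p).$$
When $p=q$ these vanish on $A$. Modulo them, every quadric is a combination of the $8^g$ forms $B_\chi(s,d_0)$. So they span the quadrics in $I$.

Let $\mathcal G$ be the finite Heisenberg group generated by the substitutions $x_j\mapsto x_{j+u}$ and $x_j\mapsto i^{\,j\cdot u}x_j$. It acts irreducibly on $W$, and acts on $A$ through the translations by $A[4]$. For every $p$, these substitutions take $G^p_{\chi,s,d}$ to $G^p_{\chi,s+2u,d}$ and to $i^{\,s\cdot u}G^p_{\chi,s,d}$.

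Now let $p=q+\epsilon\dot q$ be a symmetric vector satisfying (4). Abbreviate the indices and write $G^p_\nu=G_\nu+\epsilon\dot G_\nu$. By (4) these quadrics vanish at $p$, and hence on the whole orbit $\mathcal Gp$.

Suppose that $\sum l_\nu G_\nu=0$, where the $l_\nu$ are all constant or all linear. Evaluating $\sum l_\nu G^p_\nu$ on $\mathcal Gp$ shows that $\sum l_\nu\dot G_\nu$ vanishes on $A[4]$. On $A$ it is a section of $8\Theta$ or $12\Theta$, so it lies in $I$ by Lemma 2.1. The same conclusion is obvious for the trivial syzygies. Therefore $G_\nu\mapsto\dot G_\nu$ defines a $\mathcal G$-invariant section of the normal bundle $\mathcal N$ of $A$, which depends linearly on $\dot q$.

If this section is zero, then $\dot G_\nu(q)=0$, and so $G_\nu(p)=0$, for all $\nu$. Then $\dot q$ is tangent to the cone over $A$, so that $\dot q=\lambda q+\partial_vX(0)$ for some $\lambda\in\mathbb C$ and $v\in\mathbb C^g$. The last term is odd under $j\mapsto-j$, and so vanishes. Thus the tangent space to $\mathcal R_g$ injects into $H^0(\mathcal N)^{\mathcal G}$.

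Finally, there are exact sequences
$$0\to\mathcal E\to W^\vee\otimes\mathcal O(4\Theta)\to\mathcal N\to0,\qquad 0\to\mathcal O\to\mathcal E\to T_A\to0,$$
where the class of the second is a non-zero multiple of the polarization. The invariants in $W^\vee\otimes W$ are the scalars, and these come from $H^0(\mathcal O)$. So $H^0(\mathcal N)^{\mathcal G}$ injects into $H^1(\mathcal E)$. The map $H^0(T_A)\to H^1(\mathcal O)$ is bijective and $H^1(T_A)\to H^2(\mathcal O)$ is surjective. Hence $h^1(\mathcal E)=g^2-\binom g2=g(g+1)/2$. ∎

## 3. The Schottky–Jung relations to first order

Let $C$ be a curve with a symplectic basis of homology, indexed by $0,\dots,g-1$, and period matrix $\tau$. Put $e=(1,0,\dots,0)$ and $\eta=e/2$. Let $p:\widetilde C\to C$ be the étale double cover defined by $\eta$, and $P$ its Prym variety. Line bundles are written additively.

We recall the following from [FR] and Chapter IV of [F]. The curves $C$ and $\widetilde C$ have period matrices
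$$\tau=\begin{pmatrix}\tau_{00}&{}^tu\\u&\tau'\end{pmatrix},\qquad
\tilde\tau=\begin{pmatrix}2\tau_{00}&{}^tu&{}^tu\\u&(\tau'+\rho)/2&(\tau'-\rho)/2\\u&(\tau'-\rho)/2&(\tau'+\rho)/2\end{pmatrix},$$
where $\rho\in\mathfrak H_{g-1}$ is a period matrix of $P$. The map $p^*$ is $(x_0,x')\mapsto(2x_0,x',x')$, and $P$ is embedded by $w\mapsto(0,w,-w)$. The covering involution exchanges the last two blocks. The *Schottky–Jung relations* say that
$$\theta_{[a,b]}(\rho)^2=c\;\theta_{[0a,0b]}(\tau)\,\theta_{[0a,1b]}(\tau)\tag{5}$$
for every even characteristic $[a,b]$ of genus $g-1$, with $c\ne0$ independent of $[a,b]$. The pairs that appear on the right are exactly the pairs of even characteristics that differ by $\eta$.

For every $\tau\in\mathfrak H_g$, changing the sign of the summation index gives
$$\vartheta_{(1,\sigma)}(e/4,\tau)=0\qquad(\sigma\in(\mathbb Z/2)^{g-1}).\tag{6}$$
Put $\beta(\tau)=(\vartheta_{(0,\sigma)}(e/4,\tau))_\sigma$. This vector is non-zero, since $|2\Theta|$ has no base points. Multiplying the series gives $\theta_{[0a,0b]}(\tau)\theta_{[0a,1b]}(\tau)=Q_{[a,b]}(\beta(\tau))$. So (5) is equivalent, over $\mathbb C$ or over $\mathbb C[\epsilon]$, to the statement that $\beta(\tau)$ and $\alpha(\rho)$ are proportional.

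For $x\in\mathbb C^g$ and $w\in\mathbb C^{g-1}$ put
$$F(x,w)=\sum_\sigma\vartheta_{(0,\sigma)}(x,\tau)\,\vartheta_\sigma(w,\rho).$$
Let $\delta$ be the theta-characteristic such that $\theta(z,\tau)=0$ exactly when $\delta+z$ is effective. The characteristic $m=[a,b]$ then corresponds to $\kappa_m=\delta+(\tau a+b)/2$. Put $L_x=\delta+x+e/4$.

**Lemma 3.1.**

1. *$F(x,w)$ is the Riemann theta function of $\widetilde C$ at the point corresponding to $p^*L_x+w$.*
2. *Let $n=[a,b]$ be even, and let $m$ be $[0a,0b]$ or $[0a,1b]$. If $L_x=\kappa_m$, then $F(x,\cdot)$ is a non-zero multiple of $\theta_n(\cdot,\rho)^2$.*
3. *If $h^0(L_x)=r$ and $h^0(L_x+\eta)=0$, then $F(x,\cdot)$ vanishes to order at least $2r$ at $w=0$.*

*Proof.* (1) In the series for $\theta((2x_0,x'+w,x'-w),\tilde\tau)$, replace the summation index $(k_0,k,k')$ by the pair $(2k_0,k+k')$ and $k-k'$. The result is $F(x,w)$.

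It remains to identify the analogue $\tilde\delta$ of $\delta$ on $\widetilde C$. The function $\theta(\cdot,\tilde\tau)$ is invariant under the covering involution, hence so is $\tilde\delta$. Thus $\tilde\delta=p^*M$ for some $M$, and $F(x,0)$ vanishes exactly when $M+x$ or $M+x+\eta$ is effective. On the other hand, equations (1), (5) and (6) show that $F(x,0)$ is a non-zero multiple of $\theta(x+e/4)\theta(x-e/4)$. Since $\Theta$ is irreducible and is preserved by no non-zero translation, $M$ is $L_0$ or $L_0+\eta$. In both cases $\tilde\delta=p^*L_0$.

(2) We can take $x=\tau(0,a)/2+(0,b)/2\pm e/4$. Then $\vartheta_{(0,\sigma)}(x)$ equals $(-1)^{\sigma\cdot b}\beta_{\sigma+a}$, up to a non-zero factor independent of $\sigma$. Now replace $\beta$ by $\alpha(\rho)$ and apply equation (2).

(3) By Riemann–Roch, $h^0(K_C-L_x+\eta)=0$ also. So $H^0(p^*L_x)$ and $H^0(K_{\widetilde C}-p^*L_x)$ have bases $s_1,\dots,s_r$ and $t_1,\dots,t_r$ that are pulled back from $C$.

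By Kempf ([K1]; [ACGH], Chapter VI), near $p^*L_x$ the theta function of $\widetilde C$ is a unit times $\det(f_{ij})$. Here the $f_{ij}$, for $1\le i,j\le r$, vanish at $p^*L_x$ and have differentials $s_it_j$ there. These differentials are invariant under the involution, so they vanish on the tangent space of $P$. Hence every $f_{ij}$ vanishes to order at least $2$ at $p^*L_x$ when restricted to $p^*L_x+P$. ∎

Say that $\xi\in T_\tau\mathfrak H_g$ *preserves the relations for $\eta$* if there is a $\zeta$ such that (5) holds for $\tau+\epsilon\xi$ and $\rho+\epsilon\zeta$, with $c\in\mathbb C[\epsilon]$. By changing the symplectic basis we extend this definition, and Lemma 3.1, to every $\eta$ of order $2$.

If $L$ is a double point of $\Theta$, that is, $h^0(L)=2$, we write $q_L\in\operatorname{Sym}^2H^0(K_C)$ for the Hessian of $\theta$ there.

**Proposition 3.2.** *Suppose that $\xi$ preserves the relations for $\eta$. Then $\langle\xi,q_L\rangle=0$ for every double point $L$ with $h^0(L+\eta)=0$.*

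*Proof.* By hypothesis $\partial_\xi\beta$ is a linear combination of $\alpha(\rho)$ and $\partial_\zeta\alpha(\rho)$. Write $L=L_x$ and consider the linear form
$$\ell(u)=\sum_\sigma\vartheta_{(0,\sigma)}(x,\tau)\,u_\sigma.$$
By Lemma 3.1(3), $F(x,\cdot)$ vanishes to order at least $4$ at the origin. Hence
$$\ell(\alpha)=F(x,0)=0,\qquad 8\pi i\,\ell(\partial_\zeta\alpha)=\langle\zeta,\operatorname{Hess}_wF(x,0)\rangle=0.$$
Therefore $\ell(\partial_\xi\beta)=0$.

Since (6) holds identically in $\tau$, the heat equation gives $\operatorname{Hess}\vartheta_{(1,\sigma)}(e/4)=0$. So, by (1),
$$8\pi i\,\ell(\partial_\xi\beta)=\big\langle\xi,\operatorname{Hess}_y\big(\theta(x+y)\theta(x-y)\big)\big|_{y=e/4}\big\rangle=\theta(x-e/4)\,\langle\xi,q_L\rangle.$$
The second equality holds because $\theta$ and its first derivatives vanish at $x+e/4$. Finally $\theta(x-e/4)\ne0$, because $L+\eta$ is not effective. ∎

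Let $I_2(C)$ be the kernel of $\operatorname{Sym}^2H^0(K_C)\to H^0(2K_C)$. This map is dual to the derivative of the period map. So $I_2(C)^\perp$ consists of those $\xi$ that come from deformations of $C$. Its dimension is $2g-1$ if $C$ is hyperelliptic and $3g-3$ otherwise.

**Lemma 3.3.** *The quadrics $q_L$ span $I_2(C)$.*

*Proof.* If $C$ is not hyperelliptic, this is Green's theorem [G] when $g\ge4$, and $I_2(C)=0$ when $g=3$.

Suppose that $C$ is $v^2=f(x)$, with hyperelliptic class $H$. Identify $H^0(K_C)$ with the polynomials of degree at most $g-1$, and $\operatorname{Sym}^2H^0(K_C)$ with symmetric polynomials in $x,x'$. Then $I_2(C)$ consists of those divisible by $(x-x')^2$.

Take $L=H+D$, where $D$ is a general effective divisor of degree $g-3$, lying over the roots of a polynomial $h$. The matrix $(s_it_j)$ has entries $h,xh,xh,x^2h$. So $q_L$ is a non-zero multiple of $(x-x')^2h(x)h(x')$, and these polynomials span $I_2(C)$. ∎

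**Theorem 3.4.** *For every smooth curve $C$, a tangent vector $\xi$ preserves the relations for all $\eta$ if and only if it comes from a deformation of $C$.*

*Proof.* Deformations of $C$ certainly preserve the relations. Conversely, let $L$ be a double point of $\Theta$. By Lemma 2.1, with $k=1$ and $N=2$, there is a $2$-torsion point $\eta$ with $h^0(L+\eta)=0$, and necessarily $\eta\ne0$. So $\langle\xi,q_L\rangle=0$ by Proposition 3.2. Now apply Lemma 3.3. ∎

## 4. Octic equations in the spinorial co-ordinates

Let $\mathcal T$ be Teichmüller space. For each $\eta$ of order $2$, fix a change of marking that makes $\eta$ equal to $e/2$, and let $\rho_\eta:\mathcal T\to\mathfrak H_{g-1}$ be the resulting Prym period matrix. The even characteristics $n$ of genus $g-1$ then correspond bijectively to the pairs $\{m,m+\eta\}$ of even characteristics of genus $g$. The transformation formula for theta-constants, which holds on all of $\mathfrak H_g$, turns (5) into
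$$\theta_n(\rho_\eta)^2=c_\eta^2\,\varepsilon_{\eta,n}^2\,\theta_m(\tau)\,\theta_{m+\eta}(\tau).\tag{7}$$
Here $c_\eta$ is a holomorphic unit on $\mathcal T$, and $\varepsilon^2_{\eta,n}$ is an eighth root of unity supplied by that formula.

At each point some theta-constant is non-zero, so (7) shows that every even $\theta_m$ is locally a square on $\mathcal T$. None vanishes identically, since the mapping class group permutes them transitively up to units. As $\mathcal T$ is simply connected, we obtain Tsuyumine's functions $\psi_m$, with $\psi_m^2=\theta_m$. Fix a choice of them. Then, for suitable constant signs in the $\varepsilon_{\eta,n}$,
$$\theta_n(\rho_\eta)=c_\eta\,\varepsilon_{\eta,n}\,\psi_m\psi_{m+\eta}.\tag{8}$$
These finitely many signs can be read off at any one curve with no vanishing theta-constant.

Define $\mathcal S\subset\mathbb P_g$, with co-ordinates $y_m$, by the following octic equations:

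* Riemann's quartics of genus $g$, evaluated at $(y_m^2)_m$;
* for each $\eta$, Riemann's quartics of genus $g-1$, evaluated at $(\varepsilon_{\eta,n}\,y_my_{m+\eta})_n$.

Then $\Psi=(\psi_m)$ maps $\mathcal T$ to $\mathcal S$. Let $\mathcal S^\circ\subset\mathcal S$ be the locus where $(y_m^2)$ is the vector of theta-constants of an indecomposable principally polarized abelian variety. By Proposition 2.3 it is an open subscheme.

A mapping class changes $\Psi$ by a permutation of the co-ordinates and by sixteenth roots of unity. So the group $\Gamma$ of mapping classes $\gamma$ with $\Psi\circ\gamma=\Psi$ has finite index. Put $\widetilde M_g=\mathcal T/\Gamma$, a finite cover of $M_g$.

**Theorem 4.1.** *For every $g\ge3$, the map $\Psi$ induces an isomorphism from $\widetilde M_g$ onto a connected component of the scheme $\mathcal S^\circ$. In particular, $\mathcal S$ is smooth of dimension $3g-3$ at every point of $\Psi(\mathcal T)$.*

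We begin by bounding the tangent space. Fix a point of $\mathcal T$, with curve $C$, and let $y=(\psi_m)$ be its image. Let $V$ be the tangent space at $y$ to the affine cone over $\mathcal S$.

Take $\dot y\in V$. By (8) and Proposition 2.3, applied in genus $g$ and in genus $g-1$, there are unique $\lambda,\xi,\mu_\eta,\zeta_\eta$, depending linearly on $\dot y$, such that
$$2y_m\dot y_m=\lambda\,\theta_m(\tau)+\partial_\xi\theta_m(\tau),\tag{9}$$
$$c_\eta\varepsilon_{\eta,n}(\dot y_my_{m+\eta}+y_m\dot y_{m+\eta})=\mu_\eta\,\theta_n(\rho_\eta)+\partial_{\zeta_\eta}\theta_n(\rho_\eta).\tag{10}$$
The identity $(y_my_{m+\eta})^2=y_m^2y_{m+\eta}^2$, applied to $y+\epsilon\dot y$, shows that $\tau+\epsilon\xi$ and $\rho_\eta+\epsilon\zeta_\eta$ satisfy (7). So $\xi\in I_2(C)^\perp$ by Theorem 3.4.

The kernel of $\dot y\mapsto(\lambda,\xi)$ is
$$V_0=\{\dot y\in V:\ \dot y_m=0\text{ whenever }y_m\ne0\}.$$
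Hence
$$\dim T_y\mathcal S\le\dim I_2(C)^\perp+\dim V_0.\tag{11}$$
Note also that if $y_m=0$, then $\theta_n(\rho_\eta)=0$ and (10) becomes
$$4\pi i\,c_\eta\varepsilon_{\eta,n}\,y_{m+\eta}\,\dot y_m=\langle\zeta_\eta,\operatorname{Hess}\theta_n(0,\rho_\eta)\rangle.\tag{12}$$

**Lemma 4.2.** *If $C$ is not hyperelliptic, then $V_0=0$.*

*Proof.* Every Prym variety of $C$ is indecomposable ([M2], §7). If $\dot y\in V_0$, then $(y_m+\epsilon\dot y_m)^2=y_m^2$ for all $m$. So the squares of the theta-constants of $\rho_\eta+\epsilon\zeta_\eta$ are proportional to those of $\rho_\eta$. That is, $\partial_{\zeta_\eta}\alpha\in\mathbb C\alpha$, and $\zeta_\eta=0$ by Lemma 2.2.

If $y_m=0$, choose $\eta$ such that $m+\eta$ is even and $y_{m+\eta}\ne0$. Then (12) gives $\dot y_m=0$. ∎

**Lemma 4.3.** *If $C$ is hyperelliptic, then $\dim V_0\le g-2$.*

*Proof.* Let $B\subset\mathbb A^1$ be the set of $2g+2$ branch points and $H$ the hyperelliptic class. For $T\subset B$, let $w_T$ be the sum of the ramification points over $T$, and put $f_T=\prod_{t\in T}(x-t)$.

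The even theta-characteristics are the classes $\kappa_T=(r-1)H+w_T$, where $r\ge0$ is even and $|T|=g+1-2r$, and $h^0(\kappa_T)=r$ ([M3], Chapter IIIa). We index the co-ordinates by $T$. For $Q\subset B$ of even order put $\eta_Q=w_Q-\frac12|Q|H$. If $|Q|=2r$ and $Q\cap T=\emptyset$, then $\kappa_T+\eta_Q=\kappa_{T\cup Q}$, which is not effective.

Take $\dot y\in V_0$, and take $T$ and $Q$ in this way with $r\ge2$. Let $n$ correspond to the pair $\{\kappa_T,\kappa_{T\cup Q}\}$. By parts (2) and (3) of Lemma 3.1, $\theta_n(\cdot,\rho_{\eta_Q})$ vanishes to order at least $r$ at $0$. So if $r\ge4$, then (12) gives $\dot y_T=0$.

Now let $r=2$, so that $|Q|=4$ and $|T|=g-3$. Let $C_1$ and $C_2$ be the curves $v_1^2=f_Q$ and $v_2^2=f_{B\setminus Q}$, of genus $1$ and $g-2$. Then $\widetilde C=C_1\times_{\mathbb P^1}C_2$. Pulling back by the projections $p_1,p_2$ identifies the product $J_1\times J_2$ of their Jacobians with $P$, as principally polarized abelian varieties ([M2], §7).

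Let $w'_T$ be the sum of the ramification points of $C_2$ over $T$. It is a theta-characteristic with $h^0=1$. We have $p^*\kappa_T=p_1^*H_1+p_2^*w'_T$, where $H_1$ has degree $2$. Every class of degree $2$ on $C_1$ is effective, so $p^*\kappa_T+p_1^*N_1+p_2^*N_2$ is effective whenever $w'_T+N_2$ is. By Lemma 3.1, the divisor of $\theta_n$ therefore contains $J_1\times D$, where $D=W_{g-3}(C_2)-w'_T$.

This divisor is a translate of the theta divisor of $J_1\times J_2$, so it equals $\{a\}\times J_2+J_1\times D$ for some $a$. Now $D$ is smooth at $0$, with conormal vector $f_T\,dx/v_2$, while $\theta_n$ vanishes at $0$ to order at least $2$. So $a=0$, and $\operatorname{Hess}\theta_n(0)$ is a non-zero multiple of $(dx/v_1)\cdot(f_T\,dx/v_2)$.

Define a linear form on the polynomials of degree at most $g-3$ by
$$\ell_Q(h)=\big\langle\zeta_{\eta_Q},\,(dx/v_1)\cdot(h\,dx/v_2)\big\rangle.$$
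By (12), if $|T|=g-3$ and $T\cap Q=\emptyset$, then $\dot y_T=0$ if and only if $\ell_Q(f_T)=0$.

Suppose that $\ell_Q=0$, and that $Q'$ is a set of order $4$ with $|Q\cup Q'|=5$. Then $\ell_{Q'}(f_T)=0$ for every $T$ of order $g-3$ disjoint from $Q\cup Q'$. The complement of $Q\cup Q'$ has $2g-3\ge g-2$ elements, so these $f_T$ span the polynomials of degree at most $g-3$, by Lagrange interpolation. Hence $\ell_{Q'}=0$.

Any two sets of order $4$ are joined by a chain of such steps. So if one $\ell_Q$ vanishes, then they all do, and $\dot y=0$. Thus $\dot y\mapsto\ell_Q$ embeds $V_0$ in a space of dimension $g-2$. ∎

**Lemma 4.4.** *$\Psi$ is an immersion.*

*Proof.* Suppose that $d\Psi$ kills $u\in H^1(T_C)$. By (8) and Igusa's theorem, $\tau$ and all the $\rho_\eta$ are stationary in the direction $u$. So $u$ annihilates the images in $H^0(2K_C)$ of $\operatorname{Sym}^2H^0(K_C)$ and of every $\operatorname{Sym}^2H^0(K_C+\eta)$ ([B], §7).

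If $C$ is not hyperelliptic, the first image is everything, by Noether's theorem. If $C$ is hyperelliptic, it is the part invariant under the hyperelliptic involution. The anti-invariant part consists of the products $h\,dx^2/v_1v_2$ with $\deg h\le g-3$, and these come from $\eta_Q$ with $|Q|=4$. So $u=0$ in both cases. ∎

*Proof of Theorem 4.1.* By (11) and Lemmas 4.2 and 4.3, $\dim T_y\mathcal S\le3g-3$ for every $y\in\Psi(\mathcal T)$. With Lemma 4.4, this shows that $\mathcal S$ is smooth at $y$ and that $\Psi:\mathcal T\to\mathcal S^\circ$ is a local isomorphism.

Suppose that $\Psi(t)=\Psi(t')$. Then there is a holomorphic map $\phi:U\to\mathcal T$, on a connected neighbourhood $U$ of $t$, with $\phi(t)=t'$ and $\Psi\circ\phi=\Psi$. By Torelli's theorem, each $u\in U$ satisfies $\phi(u)=\gamma(u)$ for some mapping class $\gamma$. There are only countably many mapping classes, so a single $\gamma$ agrees with $\phi$ on all of $U$. Then $\Psi\circ\gamma=\Psi$ on $U$, and hence on $\mathcal T$. That is, $\gamma\in\Gamma$. So $\widetilde M_g\to\mathcal S^\circ$ is an open immersion.

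By stable reduction, $M_g$ is proper over the indecomposable locus in $A_g$, and hence so is $\widetilde M_g$. This map factors through $\mathcal S^\circ$, so the image of $\widetilde M_g$ in $\mathcal S^\circ$ is closed. It is also open and connected. ∎

**Remark 4.5.** It follows that a family of indecomposable solutions of the octics over a connected base, reduced or not, comes from a morphism to $\widetilde M_g$ as soon as one of its members lies in $\Psi(\mathcal T)$.

## 5. Comparison with the classical Schottky loci

The classical loci are obtained by eliminating the square roots. Let $\mathcal Z\subset\mathbb P^{2^{g-1}-1}$ be the closure of $\alpha(\mathfrak H_{g-1})$, with its reduced structure. The big Schottky scheme is $\beta^{-1}(\mathcal Z)\subset\mathfrak H_g$. The small one is the intersection of its translates under $Sp_{2g}(\mathbb Z)$.

Elimination can superimpose different choices of sign, because $\mathcal Z$ might have several branches at the point $\alpha(\rho)$. The next lemma will exclude this for a general Prym variety.

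**Lemma 5.1.** *Let $\rho_0$ be a period matrix of a general hyperelliptic curve of genus $h\ge3$. Then $\alpha:A_h(2,4)\to\mathbb P^{2^h-1}$ is a closed embedding over a Zariski neighbourhood of $\alpha(\rho_0)$.*

*Proof.* The map $\alpha$ extends to a finite morphism on the Satake compactification [vG]. By Lemma 2.2 it is unramified at $\rho_0$. So it is enough to show that $\rho_0$ is the only point in its fibre.

Let $\Sigma$ be the set of characteristics $n$ with $\theta_n(\rho_0)\ne0$. The differences of elements of $\Sigma$ include every $\eta_Q$ with $|Q|=2$, and these generate the $2$-torsion. So $\Sigma$ lies in no affine hyperplane. At a boundary point, the characteristics of the non-vanishing theta-constants do lie in an affine hyperplane. Hence the fibre misses the boundary.

Suppose that $\rho_1$ is in the fibre. Its theta-constants vanish in the same pattern as those of $\rho_0$. By Mumford's characterization ([M3], IIIa, §9; [P]), $\rho_1$ belongs to a hyperelliptic curve whose branch points are labelled compatibly with those for $\rho_0$. By Thomae's formula the two sets of branch points have the same cross-ratios. So $\rho_1=\gamma\rho_0$ with $\gamma\in\Gamma_h(2)$.

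Up to a common factor, $\gamma$ multiplies $\theta_n^2$ by $(-1)^{l(n)}$, where the linear form $l$ is zero exactly when $\gamma\in\Gamma_h(2,4)$. Here $l$ is constant on $\Sigma$, and so it is zero. ∎

**Theorem 5.2.** *Let $g\ge4$. Near the period matrix of a general curve, the big and the small Schottky schemes are smooth and coincide with the Jacobian locus.*

*Proof.* Every hyperelliptic Jacobian of dimension $g-1$ is the Prym variety of a hyperelliptic curve of genus $g$, for a point $\eta_Q$ with $|Q|=2$. Since $\mathcal T$ is irreducible, Lemma 5.1 applies to the Prym variety of a general pair $(C,\eta)$. Thus $\mathcal Z$ is, near $\alpha(\rho)$, the isomorphic image of a neighbourhood of $\rho$. Hence every tangent vector $\xi$ to the big scheme at $\tau$ preserves the relations for $\eta$.

By Lemma 2.1, every curve has some $\eta$ for which there is a double point $L$ with $h^0(L+\eta)=0$. This condition is constructible and the moduli space of pairs $(C,\eta)$ is irreducible. So it holds for a general pair.

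If $g\ge5$, then $W^1_{g-1}(C)$ is irreducible for general $C$ ([ACGH], Chapter V), so such $L$ are dense in it. If $g=4$, then a single $q_L$ spans $I_2(C)$. In both cases Proposition 3.2 and Lemma 3.3 give $\xi\in I_2(C)^\perp$.

So the tangent space to the big scheme has dimension at most $3g-3$. The big scheme contains the small one, which contains the Jacobian locus, and the Jacobian locus has dimension $3g-3$. The theorem follows. ∎

## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of algebraic curves I*, Springer, 1985.

[AM] A. Andreotti, A. Mayer, On period relations for abelian integrals on algebraic curves, *Ann. Scuola Norm. Sup. Pisa* 21 (1967).

[B] A. Beauville, Variétés de Prym et jacobiennes intermédiaires, *Ann. Sci. École Norm. Sup.* 10 (1977).

[BL] C. Birkenhake, H. Lange, *Complex abelian varieties*, 2nd ed., Springer, 2004.

[C] A. Collino, The fundamental group of the Fano surface I, in *Algebraic threefolds*, Lecture Notes in Math. 947, 1982.

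[D1] R. Donagi, Big Schottky, *Invent. Math.* 89 (1987).

[D2] R. Donagi, Non-Jacobians in the Schottky loci, *Ann. of Math.* 126 (1987).

[F] J. Fay, *Theta functions on Riemann surfaces*, Lecture Notes in Math. 352, 1973.

[FGS] H. Farkas, S. Grushevsky, R. Salvati Manni, An explicit solution to the weak Schottky problem, *Algebr. Geom.* 8 (2021).

[FR] H. Farkas, H. Rauch, Period relations of Schottky type on Riemann surfaces, *Ann. of Math.* 92 (1970).

[FS] E. Freitag, R. Salvati Manni, *Riemann relations*, arXiv:2612.08658.

[vG] B. van Geemen, Siegel modular forms vanishing on the moduli space of curves, *Invent. Math.* 78 (1984).

[vGI] B. van Geemen, E. Izadi, The tangent space to the moduli space of vector bundles on a curve and the singular locus of the theta divisor of the Jacobian, *J. Algebraic Geom.* 10 (2001).

[G] M. Green, Quadrics of rank four in the ideal of a canonical curve, *Invent. Math.* 75 (1984).

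[Gr] S. Grushevsky, The Schottky problem, arXiv:1009.0369.

[I1] J.-I. Igusa, *Theta functions*, Springer, 1972.

[I2] J.-I. Igusa, On the irreducibility of Schottky's divisor, *J. Fac. Sci. Univ. Tokyo* 28 (1981).

[K1] G. Kempf, On the geometry of a theorem of Riemann, *Ann. of Math.* 98 (1973).

[K2] G. Kempf, Projective coordinate rings of abelian varieties, in *Algebraic analysis, geometry, and number theory*, Johns Hopkins Univ. Press, 1989.

[K3] G. Kempf, Linear systems on abelian varieties, *Amer. J. Math.* 111 (1989).

[Ma] M. Mastroeni, Koszul almost complete intersections, *J. Algebra* 501 (2018).

[M1] D. Mumford, On the equations defining abelian varieties I, II, *Invent. Math.* 1 (1966), 3 (1967).

[M2] D. Mumford, Prym varieties I, in *Contributions to analysis*, Academic Press, 1974.

[M3] D. Mumford, *Tata lectures on theta II*, Birkhäuser, 1984.

[PS] G. Pareschi, R. Salvati Manni, 2-torsion points on theta divisors, *Int. Math. Res. Not.* (2021).

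[P] C. Poor, The hyperelliptic locus, *Duke Math. J.* 76 (1994).

[SJ] F. Schottky, H. Jung, Neue Sätze über Symmetralfunktionen und die Abel'schen Funktionen der Riemann'schen Theorie, *Sitzungsber. Preuss. Akad. Wiss.* (1909).

[SB] N. I. Shepherd-Barron, Thomae's formulae for non-hyperelliptic curves and spinorial square roots of theta-constants on the moduli space of curves, arXiv preprint, 2008.

[Si] C. Siegel, The Schottky problem in genus five, arXiv:1302.5946.

[T] S. Tsuyumine, Thetanullwerte on a moduli space of curves and hyperelliptic loci, *Math. Z.* 207 (1991).
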